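\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\P}{{\mathbb P}}
\newcommand{\Ab}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\af}{{\mathfrak a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\trdeg}{trdeg}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theor]{Remark}
\newtheorem{examp}[theor]{Example}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}

\title{The Grothendieck--Serre conjecture\\ for semistable schemes}
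\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a generically trivial torsor under a reductive group scheme on a strictly semistable scheme over a discrete valuation ring is Zariski locally trivial. There are no restrictions on the dimension, the residue fields, or the group. More generally, the Grothendieck--Serre conjecture holds for all semilocal rings that are geometrically regular over $V[x_1,\dots,x_n]/(x_1^{a_1}\cdots x_n^{a_n}-\pi)$, where $V$ is a discrete valuation ring with uniformizer $\pi$. In particular, it holds for a regular local ring of residue characteristic $p$ in which $p$ is a unit times a monomial in regular parameters with an exponent prime to $p$. The proof shows that such a torsor comes from a generically trivial torsor on a smooth $V$-scheme.
\end{abstract}

\section{Introduction}

This paper deals with the question of when a torsor that has a rational section also has a regular one. A model case is classical: two non-degenerate quadratic forms over a discrete valuation ring containing $1/2$ are isomorphic as soon as they are isomorphic over the fraction field. Serre \cite{Ser} and Grothendieck \cite{Gro} conjectured that the same is true in any dimension and for any reductive group. Namely, if $R$ is a regular local ring with fraction field $K$ and $G$ is a reductive group scheme over $R$, then the map
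\begin{equation}\label{eq-main}
H^1(R,G)\to H^1(K,G)
\end{equation}
should have trivial kernel.

For rings containing a field this was proved by Fedorov and Panin \cite{FP,Pan}. For unramified rings of mixed characteristic it was proved by \v{C}esnavi\v{c}ius for quasi-split groups \cite{Ces}, by Guo and Liu for constant groups \cite{GL}, by \v{C}esnavi\v{c}ius and Fedorov for totally isotropic groups \cite{CF}, and finally by Liu for all groups \cite{Liu}. Liu's theorem covers all rings that are geometrically regular over a Dedekind ring. Beyond this class much less is known. One has the case of tori \cite{CTS}, the case of henselian rings, which follows from dimension one \cite{Guo1}, the case of quasi-split groups in dimension two \cite{Nis,Guo2}, and some sporadic cases listed in \cite{Liu}. Our aim is to treat all reductive groups over the ramified rings that one meets first in arithmetic geometry, the local rings of semistable models.

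Let $V$ be a discrete valuation ring with uniformizer $\pi$. We show (Theorem~\ref{theor-main}) that \eqref{eq-main} has trivial kernel whenever $R$ is geometrically regular over a ring of the form
$$
V[x_1,\dots,x_n]/(x_1^{a_1}\cdots x_n^{a_n}-\pi)\,.
$$
This includes the local rings of all strictly semistable $V$-schemes, as well as the regular local rings in which $p$ is a unit times a monomial in regular parameters whose exponents are not all divisible by $p$ (Corollary~\ref{corol-logsmooth}). The conjecture for an arbitrary ramified regular local ring is not proved here.

Let us describe the idea of the proof. Call a torsor {\it smoothable} if it is a pull-back of a generically trivial torsor on a smooth $V$-scheme. By Liu's theorem, a smoothable torsor over a local ring is trivial. A generically trivial torsor $E$ becomes smoothable after a blow-up: a rational section of $E$ extends to a map to a smooth compactification of a versal torsor. Thus the problem is to come back down from this blow-up. Consider the simplest case, in which $Y\to X$ is the blow-up of a regular sequence of length two, so that $Y$ is a divisor in a $\P^1$-bundle over $X$. Suppose that $E|_Y$ comes from a smooth scheme $M$ and that the divisor of poles $D\subset Y$ of a rational section is finite over $X$. The torsor depends only on the restriction of the map $Y\to M$ to a finite thickening of $D$, and such restrictions are parametrized by a Weil restriction, which is again smooth. This makes $E$ smoothable on $X$. The argument does not require $X$ to be regular. So we can replace resolution of singularities by a weaker statement: every ideal is made invertible by a sequence of blow-ups of this simplest kind. We prove the latter using division of polynomials with remainder.

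The works \cite{FP,Ces,GL,CF,Liu} rely on fibering $\Spec R$ into smooth curves, a method that goes back to \cite{CTO}. Such fibrations are not available for a ramified ring, and we use them only on the auxiliary smooth scheme $M$. It is also worth mentioning that the abelian counterpart of the conjecture, Gersten injectivity, can fail for ramified rings \cite{Fel}.

Several ingredients have well-known ancestors. Lemma~\ref{lemma-determ} and the last step of Proposition~\ref{prop-param} are variants of Quillen's dilation argument \cite{Qui}, which is also used in \cite{Liu}. The second step of that proposition is a form of the Lindel--Gabber presentation, cf.\ \cite{CTO,CF}. Lemma~\ref{lemma-order} is the algorithm of Goward \cite{Gow} and Harris \cite{Har}. The use of $\varphi$-adic expansions comes from MacLane's key polynomials \cite{Mac}, and closing a set of polynomials under remainders is familiar from real quantifier elimination \cite{Hor}. Adjoining functions as new toric coordinates is in the spirit of \cite{Tei,Tev}.

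The text is arranged in the following way. Section~\ref{sect-prelim} collects general facts on torsors with a rational section. The main result is formulated in Section~\ref{sect-statement} and proved in Section~\ref{sect-proof}. In Subsection~\ref{subsect-smoothable} we split it into two assertions, one on principalization (Theorem~\ref{theor-princ}) and one on descent (Theorem~\ref{theor-descent}). The first is proved in Subsections~\ref{subsect-models} and~\ref{subsect-division}, the second in Subsection~\ref{subsect-descent}, and they are combined in Subsection~\ref{subsect-reduction}. Consequences are discussed in Section~\ref{sect-further}.

\section{Torsors with a rational section}\label{sect-prelim}

We fix a discrete valuation ring $V$ with uniformizer $\pi$ and fraction field $F$. All schemes are Noetherian schemes over $V$. Reductive group schemes have connected fibers. A {\it divisor} is an effective Cartier divisor, and preimages of closed subschemes are scheme-theoretic. For a closed subscheme $D$, we write $ND$ for the subscheme defined by the $N$-th power of its ideal. The residue field of a point $x$ is denoted by $\kappa(x)$.

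We shall use the following result of Liu \cite[Theorem 1.3]{Liu}.

\begin{prop}\label{prop-Liu}
Let $R$ be a Noetherian semilocal ring that is flat and geometrically regular over a Dedekind ring. Then every generically trivial torsor under a reductive group scheme over $R$ is trivial.
\end{prop}

In this section $B$ is a connected smooth affine $V$-scheme and $G$ is a reductive group scheme over $B$. We assume that $G$ is the twist of a split group $G_0$ by a torsor $P\to B$ under a smooth affine $V$-group $\Ac$ acting on $G_0$. A {\it torsor} on a $B$-scheme is a torsor under the pull-back of $G$.

Let $M$ be a $B$-scheme of finite type, $H\subset M$ a closed subscheme with a locally principal ideal, $\E$ a torsor on $M$, and $s$ a section of $\E$ over $M\smallsetminus H$. The first lemma says that a pull-back of $(\E,s)$ depends only on a finite jet of the map along $H$.

\begin{lemma}\label{lemma-determ}
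There is $N\geqslant 2$ with the following property. Let $v,v'\colon T\to M$ be $B$-morphisms such that $D:=v^{-1}(H)=v'^{-1}(H)$ is a divisor and $v=v'$ on $ND$. Then there is a unique isomorphism $v^*\E\cong v'^*\E$ that takes $v^*s$ to $v'^*s$.
\end{lemma}
\begin{proof}
Cover $M$ by finitely many affine \'etale schemes $M_\alpha$, lying over \'etale $B$-schemes $B_\alpha$, such that $G$ is a closed subgroup of some $\GL_n$ over $B_\alpha$, the subscheme $H$ is given on $M_\alpha$ by an equation $h$, and $\E$ has a section $\sigma$ over $M_\alpha$. Write $s=\sigma\gamma$ with $\gamma\in G(M_\alpha[1/h])$. Choose $c$ such that the matrices $h^c\gamma^{\pm1}$ are regular for all $\alpha$, and put $N:=2c+2$.

The isomorphism is prescribed outside $D$, and it has at most one extension since $D$ is a divisor. So we may assume that $T=\Spec O$ is strictly henselian with closed point in $D$. Lift $v$ and $v'$ to some $M_\alpha$ in the same way at the closed point. The lifts agree on $ND$ and induce the same map to $B_\alpha$. Put $z:=v^*h$. Then $v'^*h\in z(1+z^{N-1}O)$, so the entries of $\gamma(v')-\gamma(v)$ are in $z^{N-c-1}O$. Hence $\gamma(v')\gamma(v)^{-1}$ is a matrix over $O$ congruent to $1$ modulo $z$. It belongs to $G(O)$, because $z$ is not a zero divisor, and gives the required extension.
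\end{proof}

\begin{lemma}\label{lemma-glue}
Suppose that $M$ is smooth over $B$, and let $N$ be as in Lemma~\ref{lemma-determ}. Let $D$ be a divisor on a $B$-scheme $T$ and $v\colon ND\to M$ a $B$-morphism with $v^{-1}(H)=D$. Then there is a torsor $\F$ on $T$, trivial outside $D$, with the following property. Let $T'\to T$ be a morphism such that the preimage $D'$ of $D$ is a divisor, and let $w\colon T'\to M$ be a $B$-morphism with $w^{-1}(H)=D'$ that agrees with $v$ on $ND'$. Then $\F|_{T'}\cong w^*\E$.
\end{lemma}
\begin{proof}
By smoothness, $v$ extends to morphisms $v_\alpha\colon T_\alpha\to M$, where the $T_\alpha$ are \'etale over $T$ and cover $D$. Since $N\geqslant 2$, after shrinking $T_\alpha$ the subscheme $v_\alpha^{-1}(H)$ is the preimage of $D$. Take the pairs $v_\alpha^*(\E,s)$ on $T_\alpha$ and the trivial torsor with its unit section on $T\smallsetminus D$. Lemma~\ref{lemma-determ} identifies them on the overlaps, and the cocycle condition follows from uniqueness. This defines $\F$. The same lemma gives compatible isomorphisms $\F\cong w^*\E$ on the induced covering of $T'$.
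\end{proof}

The next fact is the usual rigidity of the trivial torsor on a projective line.

\begin{lemma}\label{lemma-rigid}
Let $\rho\colon\Y\to M$ be the blow-up of a smooth $B$-scheme along a smooth center of codimension two, and let $\F$ be a torsor on $\Y$. Then $\F$ descends to a torsor on an open subset of $M$ that contains every point over which $\F$ is trivial on a geometric fiber of $\rho$.
\end{lemma}
\begin{proof}
Let $\E'$ be the relative spectrum of the direct image of $\OO_\F$ on $M$. The group $G$ acts on $\E'$, and the formation of $\E'$ commutes with flat base change. Let $m$ be a point of the center such that $\F$ is trivial on the fiber $\P^1_\kappa$ for some extension $\kappa$ of $\kappa(m)$. Choose a flat local homomorphism from $\OO_{M,m}$ to a complete Noetherian local ring $O$ with residue field $\kappa$. The obstructions to lifting the trivialization to the thickenings of $\P^1_\kappa$ in $\Y_O$ lie in the groups $H^1$ of quotients of free sheaves on $\P^1_\kappa$, so they vanish. By Grothendieck's existence theorem, $\F$ is trivial on $\Y_O$. As $\rho_*\OO_\Y=\OO_M$, we see that over $O$ the scheme $\E'$ is a torsor and $\F\cong\rho^*\E'$. Both properties descend to $\OO_{M,m}$ and spread out to a neighborhood of $m$.
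\end{proof}

Finally, we need a global form of Proposition~\ref{prop-Liu}: the local sections of a generically trivial torsor can be replaced by one section that depends on a parameter.

\begin{prop}\label{prop-param}
Let $M$ be a connected smooth quasi-projective $B$-scheme and $\E$ a generically trivial torsor on $M$. Then there is a closed subset $Z\subset M\times\P^1$, finite over $M$, such that the pull-back of $\E$ is trivial outside $Z$.
\end{prop}
\begin{proof}
By a {\it generic extension} of $M$ we mean an open subset of some $M\times\Ab^k$ that maps onto $M$. It is enough to trivialize $\E$ on a generic extension. Indeed, over a finite affine covering of $M$, its complement is given by polynomials in $\tau_1,\dots,\tau_k$ of degree less than some $e$, and these do not all vanish on any fiber. The substitution $\tau_i=\tau^{e^i}$ preserves this property and reduces us to $k=1$.

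Generic extensions can be composed, and $M$ has an affine one. Namely, if forms $F_i$ of the same positive degree cut out the boundary in a projective closure $\overline M$, take the open subset $\sum\tau_iF_i\ne0$ of $\overline M\times\Ab^k$. Hence we may assume that $M$ is affine, and at any moment we may replace $M$ by an affine generic extension.

{\it Step 1.} By Proposition~\ref{prop-Liu}, the torsor $\E$ is trivial on an open subset $M^0$ that is dense in each fiber of $M$ over $V$. Let $W\to M\times_VM$ be the smooth affine scheme of isomorphisms between the two pull-backs of $P$. Regard it as an $M$-scheme by the first projection. It has a section $\delta$, given by the identity. The two pull-backs of $G$ to $W$ are identified, so the pull-back of $\E$ by the second projection is a torsor $\E_W$ on the $M$-scheme $W$, and $\delta^*\E_W=\E$. It is trivial outside a closed subscheme $Z$ that is nowhere dense in each fiber over $M$.

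Let $d$ be the relative dimension of $W$ along $\delta$. If $d=0$, then $\delta$ misses $Z$ and we are done. Otherwise, cut $W$ by $d-1$ linear combinations, with indeterminate coefficients, of generators of the ideal of $\delta$. Over a generic extension, the resulting scheme $C$ is smooth of relative dimension one along $\delta$, and $Z\cap C$ is quasi-finite at the points of $\delta$. Indeed, these conditions are open and hold for generic coefficients over each point of $M$. After inverting a function equal to $1$ on $\delta$, we may assume that $C$ is a smooth affine curve over $M$ and that $Z\subset C$ is quasi-finite over $M$.

{\it Step 2.} By Zariski's main theorem, $Z$ is open in a finite $M$-scheme $\overline Z$. The subscheme $\delta\cap Z$ is finite over $M$, hence closed in $\overline Z$. Let $J\subset\OO(C)$ and $\bar J\subset\OO(\overline Z)$ be the locally principal ideals of $\delta$ and $\delta\cap Z$. Consider the pairs in $J\times\bar J$ whose components agree on $Z$. Their second components exhaust $\bar J$. Their first components generate $J$, since they generate $J\OO_Z$ and include all elements of $J$ that vanish on $Z$. Taking a combination of such pairs with indeterminate coefficients, we get over a generic extension a pair $(g,\bar g)$ such that $g$ generates $J$ along $\delta$ and $\bar g$ generates $\bar J$.

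Thus $g\colon C\to\Ab^1_M$ is \'etale along $\delta$. The morphism $\bar g\colon\overline Z\to\Ab^1_M$ is finite, and the preimage of the zero section is $\delta\cap Z$, a closed subscheme of $M$. By Nakayama's lemma, the zero section has an affine open neighborhood $U$ over which $\bar g$ is a closed immersion. We may also assume that $\bar g^{-1}(U)$ lies in $Z$ and in the \'etale locus of $g$. Let $Z_U\subset U$ be the image of $\bar g^{-1}(U)$. In the \'etale locus of $g$ over $U$, the preimage of $Z_U$ is a disjoint union of $\bar g^{-1}(U)$ and a closed subset that misses $\delta$. Removing the latter, we obtain an \'etale morphism $C'\to U$ that is an isomorphism over $Z_U$, with $\delta\subset C'$. Gluing $\E_W|_{C'}$ with the trivial torsor on $U\smallsetminus Z_U$ gives a torsor $\F$ on $U$. It is trivial outside the quasi-finite $M$-scheme $Z_U$, and its restriction to the zero section is $\E$.

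{\it Step 3.} The scheme $U$ is integral and smooth over $V$. By Proposition~\ref{prop-Liu}, there are non-zero functions $f_1,\dots,f_k$ on $U$ without common zeros such that $\F$ is trivial where $f_i\ne0$. Let $t$ be the coordinate on $U$, and let $N$ be large. Consider the maps $t$ and $t+f_i(t)^N\tau$ from $U\times\Ab^1$ to $\Ab^1_M$. On an open neighborhood of $\tau=0$, both take values in $U$ and give the same preimage of the divisor $f_i=0$. By Lemma~\ref{lemma-determ}, applied over the base $M$, the two pull-backs of $\F$ to this neighborhood are isomorphic. Now put
$$
t_0:=0,\qquad t_i:=t_{i-1}+f_i(t_{i-1})^N\tau_i\,.
$$
We obtain a morphism $t_k$ from an open neighborhood of $M\times\{0\}$ in $M\times\Ab^k$ to $U$ such that $t_k^*\F$ is the pull-back of $\E$. For $m\in M$, choose $i$ with $f_i(m,0)\ne0$. On the $\tau_i$-axis over $m$ we have $t_k=f_i(m,0)^N\tau_i$, so $t_k$ is not constant on the fiber over $m$. Therefore $t_k^{-1}(U\smallsetminus Z_U)$ is a generic extension of $M$, and $\E$ is trivial on it.
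\end{proof}

\section{Statement of the main result}\label{sect-statement}

For a non-zero vector $a=(a_1,\dots,a_n)$ of non-negative integers, put
$$
A_a:=V[x_1,\dots,x_n]/(x_1^{a_1}\cdots x_n^{a_n}-\pi)\,.
$$
This is a regular ring. We can now formulate our theorem.

\begin{theor}\label{theor-main}
Let $R$ be a Noetherian semilocal ring that is flat and geometrically regular over $A_a$ for some $a$, and let $G$ be a reductive group scheme over $R$. Then every generically trivial $G$-torsor over $R$ is trivial.
\end{theor}

\begin{examp}\label{examp-semistable}
A $V$-scheme is {\it strictly semistable} if Zariski locally it is \'etale over $\Spec A_a$ with $a=(1,\dots,1,0,\dots,0)$. Thus, on such a scheme, every generically trivial torsor under a reductive group scheme is Zariski locally trivial. For instance, the theorem applies to the local rings of $\Z_{(p)}[x_1,\dots,x_n]/(x_1\cdots x_n-p)$ and of all smooth algebras over it.
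\end{examp}

\begin{rmk}
For $a=(1)$ we have $A_a=V$, and the statement is contained in Proposition~\ref{prop-Liu}. We use that proposition and do not give a new proof of it.
\end{rmk}

The hypothesis can be checked in terms of $R$ alone in the following situation.

\begin{corol}\label{corol-logsmooth}
Suppose that $V$ is excellent with a perfect residue field of characteristic $p>0$, for example, $V=\Z_{(p)}$. Let $R$ be a regular local $V$-algebra in which
$$
\pi=u\,x_1^{a_1}\cdots x_r^{a_r}\,,
$$
where $u$ is a unit, $x_1,\dots,x_r$ are part of a regular system of parameters, and at least one $a_i$ is prime to $p$. Then every generically trivial torsor under a reductive group scheme over $R$ is trivial.
\end{corol}

This is deduced from Theorem~\ref{theor-main} in Subsection~\ref{subsect-logsmooth}.

\section{Proof of the main result}\label{sect-proof}

\subsection{Smoothable torsors}\label{subsect-smoothable}

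\begin{defin}
A {\it pencil blow-up} of a scheme is the blow-up of an intersection $D_1\cap D_2$ of two divisors whose equations form a regular sequence at every point of the intersection.
\end{defin}

\begin{defin}
Let $B$ and $G$ be as in Section~\ref{sect-prelim}. A torsor on a $B$-scheme $X$ is {\it smoothable} if it is the pull-back of a generically trivial torsor along a $B$-morphism from $X$ to a connected smooth quasi-projective $B$-scheme.
\end{defin}

Theorem~\ref{theor-main} will follow from the two assertions below.

\begin{theor}\label{theor-princ}
Suppose that $\gcd(a_1,\dots,a_n)=1$. Then for every non-zero ideal in $A_a$, there is a sequence of pencil blow-ups $X_k\to\dots\to X_0=\Spec A_a$ such that the ideal becomes invertible on $X_k$.
\end{theor}

\begin{theor}\label{theor-descent}
Let $X$ be an integral $B$-scheme that is projective over an affine $V$-scheme of finite type, let $Y\to X$ be a pencil blow-up, and let $E$ be a torsor on $X$. If $E|_Y$ is smoothable, then so is $E$.
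\end{theor}

The schemes $X_i$ are in general not even normal. This is why no regularity is assumed in Theorem~\ref{theor-descent}.

\subsection{Monomial models}\label{subsect-models}

In this subsection and the next one, $\gcd(a_1,\dots,a_n)=1$. Then $X_0=\Spec A_a$ is integral. Complete $\pi=x_1^{a_1}\cdots x_n^{a_n}$ to a basis $\pi,t_1,\dots,t_{n-1}$ of the group of Laurent monomials in $x_1,\dots,x_n$. The function field of $X_0$ is $K=F(t_1,\dots,t_{n-1})$.

\begin{defin}\label{defin-model}
A {\it monomial model} is an integral Cohen--Macaulay $V$-scheme $W$ of finite type with function field $K$, together with a finite family of divisors $D_i$ and a subgroup $\Lambda\subset K^*$ containing $F^*$, such that
\begin{itemize}
\item[(a)] at each point, the equations of the $D_i$ passing through it form a regular sequence;
\item[(b)] for each $\lambda\in\Lambda$, the Cartier divisor $\Div\lambda$ is an integral combination of the $D_i$;
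\item[(c)] $W$ is covered by affine open subsets whose rings are generated over $V$ by elements of $\Lambda$ and on which each $D_i$ is given by an element of $\Lambda$.
\end{itemize}
A {\it stratum} is an intersection of some of the $D_i$, including $W$ itself.
\end{defin}

The scheme $X_0$ with the divisors $x_i=0$ and the group generated by $F^*,t_1,\dots,t_{n-1}$ is a monomial model. There are two ways to produce new models from a given one.

First, we can perform the pencil blow-up of $D_i\cap D_j$, where $i\ne j$. We keep $\Lambda$, add the exceptional divisor $D_0$ to the family, replace $D_i$ and $D_j$ by their preimages minus $D_0$, and replace the other divisors by their preimages. Let $z_l\in\Lambda$ be a local equation of $D_l$. A chart of the blow-up is given by $z_iw=z_j$ in $W\times\Ab^1$. On it $D_0$ is given by $z_i$, the new $D_j$ is given by $w=z_j/z_i$, and the new $D_i$ is empty. So the blow-up is Cohen--Macaulay and satisfies (b) and (c). Condition (a) follows from the equality of ideals $(z_iw-z_j,z_i)=(z_j,z_i)$ and from (a) for $W$.

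\begin{lemma}\label{lemma-order}
Given finitely many elements of $\Lambda$, after a sequence of such blow-ups they are totally ordered by divisibility in each local ring.
\end{lemma}
\begin{proof}
It is enough to arrange that, for one $\lambda\in\Lambda$, either $\lambda$ or $\lambda^{-1}$ is regular at each point, since this property survives further blow-ups. Write $\Div\lambda=\sum n_iD_i$. Call a pair $(i,j)$ bad, of weight $n_i-n_j$, if $D_i$ meets $D_j$ and $n_i>0>n_j$. Blow up a bad pair $(i,j)$ of maximal weight. This pair disappears, and $n_0=n_i+n_j$. If $(0,l)$ is a new bad pair, then $(i,l)$ was bad and had greater weight. If $(l,0)$ is a new bad pair, then $(l,j)$ was bad and had greater weight. So after finitely many steps there are no bad pairs.
\end{proof}

Second, we can enlarge the group without changing the scheme.

\begin{lemma}\label{lemma-adjoin}
Let $f\in K^*$, and let $\Delta$ be an integral combination of the $D_i$. Suppose that $f$ is a section of $\OO_W(-\Delta)\subset K$ that generates this sheaf at every generic point of every stratum. Then we obtain a monomial model by adding $\Div f-\Delta$ to the family and $f$ to the group.
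\end{lemma}
\begin{proof}
The strata are Cohen--Macaulay, so a local equation of $\Div f-\Delta$ is not a zero divisor on any of them. This gives (a). Such an equation can be chosen in $f\Lambda$, which gives (c), and (b) is clear.
\end{proof}

To check the hypothesis of Lemma~\ref{lemma-adjoin} we use valuations. For a valuation $\mu$ of $K$ and a subfield $L\subset K$, let $\gr_\mu L$ be the associated graded ring. It is a domain generated by the initial forms of the elements of $L^*$. Elements whose initial forms are algebraically independent over $\gr_\mu L$ are algebraically independent over $L$. Hence for $L\subset L'$ we have
\begin{equation}\label{eq-abh}
\trdeg(\gr_\mu L'/\gr_\mu L)\leqslant\trdeg(L'/L)\,.
\end{equation}

\begin{lemma}\label{lemma-valuation}
Let $\xi$ be a generic point of a stratum. Then there is a valuation $\mu$ of $K$ centered at $\xi$ such that the initial forms of the elements of $\Lambda$ generate a ring of transcendence degree $n-1$ over $\gr_\mu F$.
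\end{lemma}
\begin{proof}
If $\xi$ is the generic point of $W$, take the trivial valuation. Otherwise, let $z_1,\dots,z_c\in\Lambda$ be equations of the divisors through $\xi$. They form a regular sequence and a system of parameters in $\OO_{W,\xi}$. The closed fiber of the blow-up of $(z_1,\dots,z_c)$ is therefore $\P^{c-1}_{\kappa(\xi)}$. Let $\mu$ be a valuation centered at its generic point. Then the initial forms of the $z_i$ are algebraically independent over $\kappa(\xi)$. Let $v\in\Spec V$ be the image of $\xi$. By (c), the field $\kappa(\xi)$ is generated over $\kappa(v)$ by initial forms of elements of $\Lambda$. Thus the ring in question has transcendence degree at least
$$
c+\trdeg(\kappa(\xi)/\kappa(v))=\dim V_v+n-1
$$
over $\kappa(v)$, where the equality is the dimension formula. Since $\gr_\mu F$ has transcendence degree $\dim V_v$ over $\kappa(v)$, we conclude by \eqref{eq-abh}.
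\end{proof}

\subsection{Division with remainder}\label{subsect-division}

\begin{proof}[Proof of Theorem~\ref{theor-princ}]
Put $K_j:=F(t_1,\dots,t_j)$. We show by induction on $j$ that for every finite set $\Sigma\subset K_j^*$, there is a monomial model, obtained from $X_0$ by pencil blow-ups, whose group contains $\Sigma$ and is generated by $t_{j+1},\dots,t_{n-1}$ and a subgroup of $K_j^*$. The theorem follows from the case $j=n-1$, with $\Sigma$ a set of generators of the ideal, and from Lemma~\ref{lemma-order}. For $j=0$ we take $X_0$.

Let $j>0$. Given $f,\varphi\in K_{j-1}[t_j]$ with $\deg\varphi>0$, repeated division gives the $\varphi$-adic expansion
\begin{equation}\label{eq-expansion}
f=\sum_kc_k\varphi^k,\qquad \deg c_k<\deg\varphi\,.
\end{equation}
Choose a finite set $\Pc$ of non-zero polynomials in $K_{j-1}[t_j]$ that contains $t_j$ and the numerators and denominators of the elements of $\Sigma$, and is closed in the following sense: for $f,\varphi\in\Pc$ with $\deg f\geqslant\deg\varphi>0$, all non-zero coefficients in \eqref{eq-expansion} belong to $\Pc$. Such a set is built by descending induction on the degree, since a coefficient of degree $e$ arises only from a pair of polynomials of degrees greater than $e$.

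Apply the induction hypothesis to the set of constant polynomials in $\Pc$. Order the non-constant ones by degree, beginning with $t_j$, which is already in the group. We add them to the group one at a time. Let $f$ be the next polynomial and $\Phi$ the set of its non-constant predecessors. The current group $\Lambda$ is generated by $\Phi$, by $t_{j+1},\dots,t_{n-1}$, and by a subgroup of $K_{j-1}^*$. For each $\varphi\in\Phi$, the non-zero coefficients in \eqref{eq-expansion} lie in $\Phi$ or in $\Lambda\cap K_{j-1}$. In particular, all non-zero terms $c_k\varphi^k$ are in $\Lambda$.

By Lemma~\ref{lemma-order}, we may assume that these terms, for all $\varphi\in\Phi$ and all $k$, are totally ordered by divisibility at each point. Let $\af_\varphi$ be the fractional ideal generated by the terms of the $\varphi$-adic expansion of $f$, and put $\af:=\bigcap_\varphi\af_\varphi$. Locally, $\af$ is generated by one of the terms. More precisely, $\af=\OO_W(-\Delta)$, where the coefficient of $D_i$ in $\Delta$ is the maximum over $\varphi$ of the minimum over $k$ of its coefficients in $\Div(c_k\varphi^k)$. Clearly, $f$ is a section of $\af$. By Lemma~\ref{lemma-adjoin}, it remains to show that $f$ generates $\af$ at a generic point $\xi$ of a stratum.

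Take $\mu$ as in Lemma~\ref{lemma-valuation}. By \eqref{eq-abh}, the ring $\gr_\mu K_{j-1}$ and the initial forms of $t_{j+1},\dots,t_{n-1}$ together have transcendence degree at most $(j-1)+(n-1-j)=n-2$ over $\gr_\mu F$. Hence some $\varphi\in\Phi$ has an initial form that is transcendental over $\gr_\mu K_{j-1}$. Choose such a $\varphi$ of the least possible degree. Each non-zero coefficient $c_k$ in \eqref{eq-expansion} lies in $K_{j-1}$ or is an element of $\Phi$ of smaller degree, so its initial form is algebraic over $\gr_\mu K_{j-1}$. It follows that the terms of least value in \eqref{eq-expansion} do not cancel. Thus
$$
\mu(f)=\min_k\mu(c_k\varphi^k)=\mu(\af_\varphi)\leqslant\mu(\af)\leqslant\mu(f)\,.
$$
Since $\mu$ is centered at $\xi$, the element $f$ generates $\af$ at $\xi$.
\end{proof}

\subsection{Descent along a pencil blow-up}\label{subsect-descent}

\begin{proof}[Proof of Theorem~\ref{theor-descent}]
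Let the two divisors be given by sections $b_1,b_2$ of line bundles $L_1,L_2$ on $X$. We may assume that they meet. Let $\P\to X$ be the $\P^1$-bundle with homogeneous coordinates $y_i\in\Gamma(\P,\OO(1)\otimes L_i)$, $i=1,2$. Then $Y$ is the divisor $b_1y_2=b_2y_1$ in $\P$. It is integral, and its Koszul resolution shows that the direct image of $\OO_Y$ is $\OO_X$. Below, a {\it fiber} means a geometric fiber of $\P\to X$. At least one fiber lies in $Y$. We are given a $B$-morphism $\phi\colon Y\to M$ to a connected smooth locally closed subscheme $M\subset\P^r_B$, and a generically trivial torsor $\E$ on $M$ with $\phi^*\E\cong E|_Y$.

\medskip
{\it Step 1.} We claim that, after changing $M$ and $r$, the following holds:
\begin{itemize}
\item[$(*)$] $\phi$ extends to a $B$-morphism $\Phi\colon\P\to\P^r_B$, and there is a form $h$ on $\P^r_B$ such that $\E$ is trivial outside $H:=M\cap\{h=0\}$ and $\eta:=\Phi^*h$ is non-zero on every fiber.
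\end{itemize}

Let $L$ be ample on $X$. Cover $X$ by $l$ non-vanishing loci of sections of powers of $L$ on which $L_1$ and $L_2$ are trivial. For large $j$ and $1\leqslant i\leqslant2l$, there is a section $c_i$ of $L^j\otimes L_1^{-i}\otimes L_2^{i-2l}$ that is invertible on the open subset with number $\lceil i/2\rceil$. Let $f_0$ and $g_0$ be the sums of $c_iy_1^iy_2^{2l-i}$ over odd and even $i$, respectively. These are sections of $\LL_0:=\OO(2l)\otimes L^j$, which is ample for large $j$. On every fiber both are non-zero, and their orders at $y_1=0$ have different parity. So $f_0/g_0$ is a non-constant function on every fiber.

Let $Z\subset M\times\P^1$ be as in Proposition~\ref{prop-param}. It is cut out by finitely many bihomogeneous forms, and the degrees of $\phi^*\OO(1)$ on the fibers $C\subset Y$ are bounded. Hence the preimage of $Z$ in $C\times\P^1$ is contained in a curve of bounded bidegree. For large $m$, this curve does not contain the graph of $(f_0/g_0)^m$, for any fiber $C\subset Y$. Put $\LL:=\LL_0^m$, $f:=f_0^m$, and $g:=g_0^m$. Let $I_Y$ be the ideal of $Y$ in $\P$. We take $m$ so large that, in addition, $H^1(\P,I_Y\otimes\LL)=0$ and the sheaves $\LL$, $I_Y\otimes\LL$, and $\LL|_Y\otimes\phi^*\OO(-1)$ are globally generated.

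The last sheaf defines a map from $Y$ to a projective space. Replacing $M$ by its product with this space in the Segre embedding, and $\E$ and $Z$ by their pull-backs, we achieve that $\phi^*\OO(1)\cong\LL|_Y$. Now define $\Phi$ by three groups of sections of $\LL$:
\begin{itemize}
\item[--] extensions $\mathbf u$ to $\P$ of the coordinates of $\phi$;
\item[--] generators $\mathbf v$ of $\LL$, including $f$ and $g$;
\item[--] generators $\mathbf w$ of $I_Y\otimes\LL$.
\end{itemize}
Replace $M$ by the scheme of points $(\mathbf u:\mathbf v:\mathbf w)$ with $(\mathbf u)\in M$ and $\mathbf w=0$, and $\E$ by its pull-back. The new $M$ is a vector bundle over the old one and contains $\Phi(Y)$. The torsor is trivial outside the closed subset $Z'\subset M$ where $g=0$ or $((\mathbf u),f/g)\in Z$. No fiber is mapped by $\Phi$ into the closure $\overline{Z'}$. For a fiber in $Y$ this follows from the choice of $m$, and on any other fiber $\mathbf w\ne0$.

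Let $h_0,\dots,h_q$ be forms of the same degree that cut out $\overline{Z'}$, and put
$$
h:=\sum_{i=0}^qh_i\,f^{ik}g^{(q-i)k},
$$
where $k$ exceeds the degree of the $\Phi^*h_i$ on the fibers. On a given fiber, not all $\Phi^*h_i$ vanish, and the non-zero summands have distinct orders at a zero of $f/g$. This proves $(*)$. Fix a section of $\E$ over $M\smallsetminus H$ and a number $N$ as in Lemma~\ref{lemma-determ}.

\medskip
{\it Step 2.} We let $b_1$, $b_2$, and $\eta$ vary. The section $\eta$ belongs to $\OO(e)\otimes L_3$ for some $e>0$ and some line bundle $L_3$ on $X$. Each line bundle on $X$ is a ratio of two globally generated ones. So $L_1,L_2,L_3$ are pulled back from line bundles, denoted by the same letters, on a product $B_0$ of projective spaces over $B$. Let $B_1\to B_0$ be the total space of $L_1\oplus L_2$. Over $B_1$ we have the universal $\P^1$-bundle $\P_1$ and the divisor $\Y_1\subset\P_1$ given by $b_1y_2=b_2y_1$. The morphism $\Y_1\to B_1$ is the blow-up of the zero section.

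Let $B_2\to B_1$ be the smooth scheme of non-zero sections of $\OO(e)\otimes L_3$ on the fibers of $\P_1$. Denote the universal section again by $\eta$. The divisors $\Delta_i:=\{\eta^i=0\}$ in $\P_1\times_{B_1}B_2$ are finite and flat over $B_2$. By $(*)$, our data define a $B$-morphism $X\to B_2$, and $Y\subset\P$ is the pull-back of $\Y_1\subset\P_1$.

\medskip
{\it Step 3.} Next we let $\Phi$ vary on $\Delta_N$, keeping the condition that the points of $Y$ go to $M$. Remove the closed subset $\Y_1\times_B(\overline M\smallsetminus M)$ from $\P_1\times_B\P^r_B$. Blow up the remaining scheme along $\Y_1\times_BM$, and let $Q$ be the open subset where a local equation $\ell$ of $\Y_1$ generates the ideal of the exceptional divisor. (This is a dilatation, see \cite{MRR}.) Locally, $M$ is given by a part $q_1,\dots,q_c$ of a system of \'etale coordinates on $\P^r_B$ over $B$, and $Q$ is obtained by adjoining the $q_i/\ell$. Hence $Q$ is smooth and quasi-projective over $\P_1$, and the map $Q\to\P^r_B$ sends the part of $Q$ over $\Y_1$ to $M$. Since $Y$ is a divisor in $\P$ and $\Phi$ maps it to $M$, the morphism $\Phi$ lifts to a $\P_1$-morphism $\hat\Phi\colon\P\to Q$.

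Let $B_3$ be the Weil restriction of $Q\times_{\P_1}\Delta_N$ along $\Delta_N\to B_2$. It is smooth over $B_2$ \cite[\S7.6]{BLR}. It is also quasi-projective, being a locally closed subscheme in a Hilbert scheme of points. The map $\hat\Phi$ gives a lift $X\to B_3$. Over $B_3$ there is a universal morphism $u\colon\Delta_N\to Q\to\P^r_B$. As $\Delta_1$ is finite and flat, the restriction of $u^*h$ to $\Delta_1$ is a section $\sigma$ of a vector bundle on $B_3$. This section vanishes on $X$.

We claim that the zero scheme of $\sigma$ is smooth over $B_1$ at the image of every geometric point $x$ of $X$. Let $C$ be the fiber over $x$. A non-zero section $\eta'\in\Gamma(C,\OO(e))$ and the restriction of $\hat\Phi$ to the divisor $\eta'^N=0$ define a point in the fiber of $B_3\to B_1$ through $x$. In this family, $\sigma$ is the restriction of $\eta=\Phi^*h$ to the divisor $\eta'=0$. For $\eta'=\eta+\varepsilon\theta$ with $\varepsilon^2=0$, this restriction equals $-\varepsilon\theta$. The map
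$$
\Gamma(C,\OO(e))\to\Gamma(\{\eta=0\},\OO(e))
$$
is surjective, because $H^1(C,\OO_C)=0$. So the differential of $\sigma$ is surjective on the relative tangent space of $B_3$ over $B_1$, and the claim follows.

Over the zero scheme of $\sigma$, the section $u^*h$ lies in the ideal of $\Delta_1$ in $\Delta_N$. This ideal is flat over the base, and over $X$ it is generated by $u^*h$. By Nakayama's lemma, the same is true over a neighborhood of the image of $X$. Thus we obtain a connected locally closed subscheme $M'\subset B_3$, smooth over $B_1$, through which $X\to B_3$ factors, and over which the zero scheme of $u^*h$ in $\Delta_N$ is $\Delta_1$.

\medskip
{\it Step 4.} Put $\Y:=\Y_1\times_{B_1}M'$. This is the blow-up of $M'$ along a smooth center of codimension two, and $Y=\Y\times_{M'}X$. The section $\eta$ is non-zero on $Y$, since $Y$ contains a fiber. As $\Y$ and $Y$ are integral, $\eta$ defines a divisor $D\subset\Y$ whose preimage in $Y$ is a divisor as well. By the construction of $Q$, the morphism $u$ restricts to $v\colon ND\to M$, and $v^{-1}(H)=D$. Lemma~\ref{lemma-glue} gives a torsor $\F$ on $\Y$ that is trivial outside $D$. Applying the same lemma to $T'=Y$ and $w=\phi$, we find that $\F|_Y\cong\phi^*\E\cong E|_Y$.

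In particular, $\F$ is trivial on the geometric fibers of $\Y\to M'$ over the points of $X$. By Lemma~\ref{lemma-rigid}, it descends to a torsor $\E'$ on an open subset of $M'$ containing the image of $X$. The torsor $\E'$ is generically trivial, because $\Y\to M'$ is birational. The torsors $\E'|_X$ and $E$ become isomorphic on $Y$. Their scheme of isomorphisms is affine over $X$ and the direct image of $\OO_Y$ is $\OO_X$, so they are isomorphic on $X$. Hence $E$ is smoothable.
\end{proof}

\subsection{A reduction to the \'etale case}\label{subsect-reduction}

\begin{proof}[Proof of Theorem~\ref{theor-main}]
Let $e:=\gcd(a_1,\dots,a_n)$. Then $V':=V[z]/(z^e-\pi)$ is a discrete valuation ring with uniformizer $z$, and $A_a=V'[x_1,\dots,x_n]/(x_1^{a_1/e}\cdots x_n^{a_n/e}-z)$. So we may assume that $e=1$. The ring $R$ is regular, and we may assume that it is a domain.

By Popescu's theorem \cite{Pop}, $R$ is a filtered colimit of smooth $A_a$-algebras. The group, the torsor, and a trivialization over some $R[1/f]$ with $f\ne0$ descend to one of them. Thus it is enough to consider a connected smooth affine scheme $S$ over $X_0=\Spec A_a$, a reductive $S$-group $G$, a generically trivial $G$-torsor $E$, and a finite set $\Sigma\subset S$, and to trivialize $E$ near $\Sigma$. We are free to shrink $S$ around $\Sigma$. By the Chinese remainder theorem, there are functions whose differentials form a basis of $\Omega^1_{S/X_0}$ near $\Sigma$. They define an \'etale map to $X_0\times\Ab^k$, which is again of the form $\Spec A_a$. Hence we may assume that $S$ is \'etale over $X_0$.

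Let us construct the base $B$. Since $S$ is normal and connected, $G$ is the twist of a split group $G_0$ by a torsor under $\Ac=G_0^{\rm ad}\rtimes\Gamma$, where $\Gamma$ is a finite group of automorphisms of a pinning \cite[XXIV.1.3, X.5.16]{SGA3}. This torsor and $E$ together form a torsor under $G_0\rtimes\Ac$. Embed the latter group in some $\GL_{m,V}$. It is smooth, with a reductive identity component and a finite group of components, so the quotient $B:=\GL_m/(G_0\rtimes\Ac)$ is a connected smooth affine $V$-scheme \cite[\S9]{Alp}. The associated vector bundle on $S$ is trivial near $\Sigma$. So, after shrinking $S$, there is a morphism $S\to B$ along which $G$ and $E$ are pulled back from a group, still denoted by $G$, and a torsor $\E$ on $B$. Shrinking $B$ and $S$ once more, we may assume that $G$ splits over a finite \'etale covering of $B$ \cite[XXIV.4.1]{SGA3}.

For such a group, Nath \cite[Theorem 1.2]{Nat} constructed a smooth projective $B$-scheme $\overline G$ that contains $G$ as a fiberwise dense open subscheme and to which the left and right translations extend. Since $B$ and $\overline G$ are normal and $G$ is smooth and affine with connected fibers, a power of an ample line bundle on $\overline G$ is $G$-linearizable \cite[Theorem 1.6]{Sum}. Therefore the twist $M:=\E\times^G\overline G$ is a connected smooth projective $B$-scheme. It contains $\E$ as a dense open subscheme, and the pull-back of the torsor $\E$ to $M$ is trivial over this subscheme.

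A rational section of $E$ defines a rational $B$-map from $S$ to $M$. Let $S'\subset S\times_BM$ be the closure of its graph. By the flattening theorem \cite[I.5.2.2]{RG}, there is a blow-up $X'\to X_0$ of a non-zero ideal such that the strict transform $S''$ of $S'$ is flat over $X'$. The scheme $S\times_{X_0}X'$ is integral and \'etale over $X'$. So $S''\to S\times_{X_0}X'$ is flat, proper, and birational, hence an isomorphism. We obtain a $B$-morphism $S\times_{X_0}X'\to M$.

By Theorem~\ref{theor-princ}, there is a sequence of pencil blow-ups $X_k\to\dots\to X_0$ that factors through $X'$. The schemes $S_i:=S\times_{X_0}X_i$ are integral and projective over $S$, and each $S_{i+1}\to S_i$ is a pencil blow-up, because $S$ is \'etale over $X_0$. As $S_k$ maps to $M$, the torsor $E|_{S_k}$ is smoothable. Applying Theorem~\ref{theor-descent} $k$ times, we conclude that $E$ is smoothable on $S$. So $E$ is the pull-back of a generically trivial torsor on a smooth quasi-projective $V$-scheme. By Proposition~\ref{prop-Liu}, that torsor is trivial near the image of $\Sigma$, whence $E$ is trivial near $\Sigma$.
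\end{proof}

\section{Further consequences}\label{sect-further}

\subsection{Log smooth rings}\label{subsect-logsmooth}

\begin{proof}[Proof of Corollary~\ref{corol-logsmooth}]
We may assume that $a_1$ is prime to $p$. Let $R'$ be the localization of $R[t]$ at the ideal generated by $t-1$ and the maximal ideal of $R$. Define a homomorphism
$$
A:=V[y_0,\dots,y_r]/(y_0y_1^{a_1}\cdots y_r^{a_r}-\pi)\to R'
$$
by $y_0\mapsto ut^{a_1}$, $y_1\mapsto x_1/t$, and $y_i\mapsto x_i$ for $i\geqslant2$. Let $k$ be the residue field of $V$, and put $\bar R:=R/(x_1,\dots,x_r)$. Modulo $y_1,\dots,y_r$, our homomorphism is a localization of the composition
$$
k[y_0]\to\bar R[y_0^{\pm1}]\to\bar R[t^{\pm1}]\,.
$$
The first map is flat with geometrically regular fibers, because $\bar R$ is regular and $k$ is perfect. The second one is \'etale, because $a_1$ is prime to $p$. The sequence $y_1,\dots,y_r$ is regular both in $A$ and in $R'$. By the local criterion of flatness, $R'$ is flat over the corresponding local ring of $A$, and the closed fiber is geometrically regular. Since $A$ is excellent, all fibers are geometrically regular by Andr\'e's theorem \cite{And}. By Theorem~\ref{theor-main}, a generically trivial torsor over $R$ becomes trivial over $R'$. It remains to put $t=1$.
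\end{proof}

\subsection{Reductive models and norms}

Since our results hold for all reductive groups, they yield the usual consequences of the conjecture, cf.\ \cite{Liu} for the unramified case.

\begin{corol}
Let $R$ be a domain as in Theorem~\ref{theor-main} or Corollary~\ref{corol-logsmooth}, with fraction field $K$.
\begin{itemize}
\item[(i)] For every reductive $R$-group $G$, the map $H^1(R,G)\to H^1(K,G)$ is injective.
\item[(ii)] Two reductive $R$-groups are isomorphic if they are isomorphic over $K$.
\item[(iii)] A unit of $R$ is a reduced norm from an Azumaya $R$-algebra $\mathcal D$ if it is a reduced norm from $\mathcal D_K$.
\end{itemize}
\end{corol}
\begin{proof}
For (i), note that the isomorphisms between two $G$-torsors form a torsor under an inner form of $G$. For (ii), consider the scheme of isomorphisms from $G$ to $G'$ modulo inner automorphisms. Its connected components are finite and \'etale over the normal ring $R$, so a $K$-point of it extends to an $R$-point. The isomorphisms above this point form a generically trivial $G^{\rm ad}$-torsor. For (iii), the elements of $\mathcal D$ with a given invertible reduced norm form an ${\rm SL}_1(\mathcal D)$-torsor.
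\end{proof}

\begin{rmk}
The special shape of the ring $A_a$ is needed only for Theorem~\ref{theor-princ}. There it provides a chain of subfields $K_j$ such that the generators $t_j$ are monomials from the start. We do not know whether every ideal in an arbitrary ramified regular local ring can be made invertible by pencil blow-ups.
\end{rmk}

\end{document}
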